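\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\car}{\operatorname{char}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\fA}{\mathfrak A}
\renewcommand{\labelenumi}{{\rm (\arabic{enumi})}}
\newcommand{\Proof}{\noindent {\it Proof}.\ \ }
\newcommand{\QED}{$\Box$ \vskip 3mm}

\title{Obstructions to deforming curves on a variety\\ of dimension at least four:\\
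{\Large Murphy's law and an application to Hom schemes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to smooth factors, the singularities of the Hilbert scheme of
smooth connected curves on an arbitrary smooth complex projective variety $V$ of
dimension at least four. They are exactly the singularities, reduced or not, of
the schemes defined over the smallest algebraically closed field of definition of $V$.
In particular Murphy's law holds on every such $V$. It also holds in positive
characteristic when $\Pic V$ is reduced. As a consequence, every singularity
defined over $\mathbb Z$ occurs on the Hom scheme from an arbitrary curve to a
rational variety which is general in its Kuranishi family.
\end{abstract}

\section{Introduction}

We fix a smooth projective variety $V$ of dimension $n$ and ask in which ways the
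deformations of a smooth connected curve $C\subset V$ can be obstructed.
The obstructions of all orders are recorded by the local ring at $[C]$ of
$\Hilb^{sc}V$, the Hilbert scheme of smooth connected curves on $V$.
Following Vakil~\cite{V}, we say that two pointed schemes have the same
{\em singularity type}, and write $(Z,z)\sim(Z',z')$, if they are joined by a chain
of smooth morphisms of pointed schemes. This relation forgets unobstructed
parameters and keeps the nilpotent structure. For $n\ge4$ and in characteristic
zero, we find all the singularity types of $\Hilb^{sc}V$.

The next two examples are special cases of the answer. In both of them $V$ is any
smooth complex projective variety with $n\ge4$, for instance a cubic $4$-fold,
an abelian variety or a ball quotient. (See \S\ref{examples}.)

\begin{ex}\label{ex:higher}
For every $r\ge2$, the scheme $\Hilb^{sc}V$ has infinitely many components which
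are generically of the type of $\Spec k[t]/(t^r)$. A general member of such a component
has a first order deformation which lifts to $k[t]/(t^r)$ but not to $k[t]/(t^{r+1})$.
If $r\ge3$, all its primary obstructions vanish.
\end{ex}

\begin{ex}\label{ex:four lines}
Let $\lambda\in\mathbb C\setminus\{0,1\}$. The singularity $xy(x-y)(x-\lambda y)=0$ occurs
on $\Hilb^{sc}V$ if and only if $\lambda$ belongs to every algebraically closed
subfield of $\mathbb C$ over which $V$ is defined.
\end{ex}

Our main result says that $\Hilb^{sc}V$ satisfies Murphy's law for each single $V$.

\begin{thm}\label{thm:murphy}
Let $V$ be a smooth projective variety of dimension $n\ge4$ over an algebraically
closed field $k$. If $\car k>0$, assume that $\Pic V$ is reduced.
Then for every scheme $Z$ of finite type over $\mathbb Z$ and every $z\in Z(k)$,
there are smooth connected curves $C\subset V$ of arbitrarily large degree such that
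$$(\Hilb^{sc}V,[C])\sim(Z_k,z).$$
\end{thm}

When $\car k=0$, there is a smallest algebraically closed subfield $k_V\subset k$
over which $V$ is defined (\cite{Buium}, \cite{Gillet}).
The Hilbert scheme is then defined over $k_V$ too. This is the only restriction on
its singularities.

\begin{thm}[$\car k=0$]\label{thm:classification}
Let $V$ be as above. A singularity type occurs on $\Hilb^{sc}V$ if and only if it is
the type of $(Z_k,z)$ for some scheme $Z$ of finite type over $k_V$ and some $z\in Z(k)$.
\end{thm}

The bound $n\ge4$ is sharp, since both theorems fail for Calabi--Yau $3$-folds
(Remark~\ref{rmk:sharp}). Our method does not settle Vakil's question
about curves in $\mathbb P^3$.

The first generically non-reduced component of $\Hilb^{sc}\mathbb P^3$ was found by
Mumford~\cite{Mumford}. Mukai and Nasu~\cite{MN} produced such components on many
uniruled $3$-folds, by showing that a certain deformation with a pole has a nonzero
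primary obstruction. For projective spaces of higher dimension, non-reduced components
are constructed in \cite{CLM}, \cite{CIK} and \cite{Nasu}, and curves lying on many
components in \cite{FP}. Vakil~\cite{V} proved Murphy's law for smooth curves in
projective spaces, whose dimension is not fixed in advance. Like his proof, ours
rests on the constructions of von Staudt and Mn\"ev (\cite{Mnev}, \cite{LV}).
We carry them out inside a linear system on $V$.

Mukai and Nasu also considered the scheme $\Hom(X,V)$ of morphisms from a curve
$X$ to $V$, and the following question on it.

\begin{prob}[{\cite[Problem 1.4]{MN}}, $k=\mathbb C$]\label{prob:hom}
Suppose that the curve $X$ is general in moduli and that $V'$ is general in the
Kuranishi family of $V$. Are all components of $\Hom(X,V')$ generically smooth?
\end{prob}

They gave a counterexample with $X$ of genus $5$ and $V$ a cubic $3$-fold.
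We show that generality of $X$ and $V'$ excludes no singularity defined over
$\mathbb Z$, in any genus.

\begin{thm}[$k=\mathbb C$]\label{thm:hom}
Let $(Z,z)$ be as in Theorem~\ref{thm:murphy}. There is a smooth projective rational
variety $V$, with nonsingular Kuranishi space, which has the following property.
For every sufficiently small deformation $V'$ of $V$ and every smooth projective
curve $X$, the singularity type of $(Z_{\mathbb C},z)$ occurs on $\Hom(X,V')$.
\end{thm}

All three theorems come from a comparison of curves with systems of linear sections.
Take a very ample line bundle $\cO(1)$ on $V$ such that
\begin{equation}\label{eq:vanishing}
H^i(V,\cO(j))=0\qquad\mbox{for $0<i<n$ and $j\ne0$.}
\end{equation}
Every high power of an ample line bundle has this property.
An {\em arrangement} $\fA$ in $V$ consists of normal irreducible closed subvarieties
$Y_a\subset V$ indexed by a finite set $\cP\sqcup\cL$, of a subset $\cP_b\subset\cP$ for
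each $b\in\cL$, and of finitely many triples $(b,c,q)$ called {\em contacts}.
They are subject to the following conditions.
\begin{enumerate}
\renewcommand{\labelenumi}{{\rm (\alph{enumi})}}
\item If $a\in\cP$, then $Y_a$ is a member of $|\cO(1)|$.
\item If $b\in\cL$, then $1\le\dim Y_b\le n-2$. Moreover $Y_b$ is contained in all the
      $Y_a$ with $a\in\cP_b$, and is the complete intersection of some of them.
\item We have $Y_b\not\subset Y_{b'}$ for distinct $b,b'\in\cL$.
      Those $Y_b$ which are curves are mutually disjoint.
\item In a contact $(b,c,q)$ we have $b,c\in\cL$, $\dim Y_b\ge2$ and $\dim Y_c=1$.
      The point $q\in Y_b\cap Y_c$ is smooth on $Y_b$, and $Y_c$ is not tangent to $Y_b$ there.
      Different contacts have different points $q$.
\end{enumerate}
A deformation of $\fA$ is a simultaneous deformation in $V$ of all the $Y_a$ and all the $q$
which preserves the inclusions in (b) and (d). These form a functor $\Def(\fA)$.
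Contacts and one-dimensional $Y_b$ are not needed for Theorem~\ref{thm:murphy}.

\begin{thm}\label{thm:arrangement}
Assume that $n\ge4$ and that $\Pic V$ is reduced. For every arrangement $\fA$ in $V$,
there are smooth connected curves $C\subset V$ of arbitrarily large degree such that
$\Hilb^{sc}V$ has at $[C]$ the singularity type of $\Def(\fA)$.
\end{thm}

To prove it, we put a curve of large degree on each $Y_a$ and join these curves at
many points. The nodes of the union cannot be smoothed, even infinitesimally,
and so they enforce the inclusions. A general link then replaces the union by a smooth curve.
This is done in \S\ref{arrangements}. Theorems~\ref{thm:murphy} and~\ref{thm:classification}
are deduced in \S\ref{hilbert}, and Theorem~\ref{thm:hom} in \S\ref{hom}.

The characteristic of $k$ is arbitrary unless stated otherwise.
The letter $A$ denotes an Artin local $k$-algebra with residue field $k$, and
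$V_A=V\times\Spec A$. We write $A'\to A$ for a small extension and $J$ for its kernel.
The functors of deformations in $V$ of a subscheme $X$ and of a flag $X\subset D$
are denoted by $\Def(X)$ and $\Def(X\subset D)$. All our functors are pro-represented
by complete local rings of closed subschemes of products of Hilbert schemes.
By Artin approximation \cite[Corollary~2.6]{Artin}, a chain of smooth morphisms
between such functors gives an equality of singularity types.

\section{Curves attached to arrangements}\label{arrangements}

In this section $n\ge4$ and $\Pic V$ is reduced, hence smooth.
Thus every line bundle on $V_A$ lifts to $V_{A'}$.
A {\em divisor of degree $d$} means a member of $|\cO(d)|$.

\subsection{General theory}\label{general}

We often use two consequences of flatness. First, if one deformation of a subscheme
contains another, then they are equal. Second, if a coherent sheaf has no nonzero
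global section, then neither has any flat deformation of it.

\begin{lem}\label{lem:flag}
Let $D$ be a divisor of degree $d$ containing a closed subscheme $X$.
Assume that $H^1(V,\cI_X(d))=0$ or that $H^1(D,\cI_{X/D}(d))=0$.
Then $\Def(X\subset D)\to\Def(X)$ is smooth.
\end{lem}
\Proof
Let $X_A\subset D_A$ be a deformation of the flag and $X'\subset V_{A'}$ a lift of $X_A$.
In the first case, lift $\cO(D_A)$ to a line bundle $L'$. The obstruction to lifting the
equation of $D_A$ to a section of $\cI_{X'}\otimes L'$ lies in $H^1(\cI_X(d))\otimes J=0$.

In the second case, note that a local equation of $D_A$ lifts to a local section of
$\cI_{X'}$. Hence the local lifts of $D_A$ containing $X'$ form a torsor under
$\cI_{X/D}(d)\otimes J$, and this torsor is trivial.
\QED

Taking $X=\emptyset$, we see that divisors of positive degree are unobstructed.

\begin{lem}\label{lem:koszul}
Let the curve $X$ be a complete intersection of divisors $D_1,\dots,D_{n-1}$ of degrees
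$d_1,\dots,d_{n-1}$. Assume that $d_1\ne d_I:=\sum_{i\in I}d_i$ for every nonempty
$I\subset\{2,\dots,n-1\}$. Then $H^1(D_1,\cI_{X/D_1}(d_1))=0$.
\end{lem}
\Proof
By the Koszul resolution on $D_1$, it suffices to show that
$H^p(\cO_{D_1}(d_1-d_I))=0$ for $p=\#I$. This group lies between
$H^p(V,\cO(d_1-d_I))$ and $H^{p+1}(V,\cO(-d_I))$.
Both vanish by \eqref{eq:vanishing}, since $1\le p\le n-2$.
\QED

\subsection{From nodal curves to smooth curves}\label{linkage}

The next proposition adapts to $V$ the generic linkage of Peskine and Szpiro~\cite{PS}
and Kleppe's linkage of families~\cite{Kleppe}. Neither $H^1(\cO_V)$ nor $H^2(\cO_V)$
is assumed to vanish.

\begin{prop}\label{prop:link}
Let $\Gamma\subset V$ be a nodal curve. Then there are smooth connected curves $C\subset V$
of arbitrarily large degree such that $(\Hilb V,[C])\sim(\Hilb V,[\Gamma])$.
They can be taken disjoint from a given curve $R$ which has no component in common with $\Gamma$.
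\end{prop}
\Proof
Let $d\gg0$ and $d_i=d+i$ for $1\le i\le n-1$. Choose a general member $F_i$ of
$|\cI_\Gamma(d_i)|$ and put $X=F_1\cap\dots\cap F_{n-1}$.

Let $\pi$ be the blow-up of $V$ along $\Gamma$. Its fiber over a point of $\Gamma$ is
$\mathbb P^{n-2}$, and the blown-up variety is smooth outside the fibers over the nodes.
Each $|\cI_\Gamma(d_i)|$ is very ample on this variety.
By the Bertini theorem, the proper transforms of the $F_i$ meet in a smooth irreducible
curve $C$, which misses $\pi^{-1}(R)$ and the fibers over the nodes.

At $p\in\Gamma$, the equations of the $F_i$ give $n-1$ vectors in the $(n-1)$-dimensional
space $\cI_\Gamma\otimes k(p)$. Square matrices of corank $\ge2$ have codimension $4$.
Hence these vectors have corank $\le1$ for all $p$, and corank $0$ for almost all $p$.
So $C$ meets each fiber of $\pi$ in at most one reduced point, and $\pi$ embeds $C$ into $V$.
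The complete intersection $X$ is generically reduced. Therefore it is the reduced curve
$\Gamma\cup C$, and
$$
\cI_{C/X}=\mathcal Hom(\cO_\Gamma,\cO_X)\simeq\omega_\Gamma\otimes\omega_X^{-1},
\qquad
\cI_{\Gamma/X}=\mathcal Hom(\cO_C,\cO_X).
$$

Let $\mathcal D$ be the functor of deformations $(\tilde F_1,\dots,\tilde F_{n-1},\tilde\Gamma)$
with $\tilde\Gamma\subset\tilde X:=\bigcap\tilde F_i$.
Since $X$ is Gorenstein and $\Gamma$ is Cohen--Macaulay, we have
$\mathcal Ext^1_X(\cO_\Gamma,\cO_X)=0$. Hence $\mathcal Hom(\cO_{\tilde\Gamma},\cO_{\tilde X})$
is flat and commutes with base change, so it is the ideal of a deformation
$\tilde C\subset\tilde X$ of $C$. The same construction with $\Gamma$ and $C$ interchanged is
inverse to this one. Thus $\mathcal D$ is also the functor of deformations
$(\tilde F_1,\dots,\tilde F_{n-1},\tilde C)$ with $\tilde C\subset\tilde X$, and we obtain
$$\Def(\Gamma)\longleftarrow\mathcal D\longrightarrow\Def(C).$$
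The left arrow is smooth by Lemma~\ref{lem:flag}, because $H^1(\cI_\Gamma(d_i))=0$.
The right arrow is smooth by the same lemma and the following:

\medskip\noindent
{\bf Claim}\quad $H^1(F_i,\cI_{C/F_i}(d_i))=0$ for every $i$.
\medskip

Put $M=K_V(\sum_{j\ne i}d_j)$, so that $\omega_X=M(d_i)\big\vert_X$.
Lemma~\ref{lem:koszul} gives $H^1(\cI_{X/F_i}(d_i))=0$. Hence the map
$$
H^1(\cI_{C/F_i}(d_i))\longrightarrow H^1(\cI_{C/X}(d_i))
=H^1(\omega_\Gamma\otimes M^{-1})=H^0(\Gamma,M)^\vee
$$
is injective. Let $\xi$ be an element of the first group. Every section of $M$ on $\Gamma$
extends to some $s\in H^0(V,M)$. The value of $\xi$ on it is the trace of the image of
$s\xi$ in $H^1(X,\omega_X)$. This image comes from $H^1(F_i,M(d_i)\big\vert_{F_i})$,
which is zero because $H^1(V,M(d_i))=H^2(V,M)=0$. Therefore $\xi=0$.
\QED

\subsection{Construction of a nodal curve}\label{nodal}

Let $\fA$ be an arrangement. For each $b\in\cL$, we fix divisors $Y_a$ $(a\in\cP_b)$ of which
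$Y_b$ is the complete intersection. By \eqref{eq:vanishing} and the Koszul resolution,
\begin{equation}\label{eq:span}
\mbox{their equations span $H^0(V,\cI_{Y_b}(1))$.}
\end{equation}
In particular, every $Y_a$ with $a\in\cP_b$ is smooth at the smooth points of $Y_b$.

For $b\in\cL$ and $a\in\cP_b$, choose a finite set $\Sigma_{ab}$ of general points of $Y_b$,
so large that
\begin{equation}\label{eq:enough points}
H^0(Y_b,\cI_{\Sigma_{ab}/Y_b}(1))=0.
\end{equation}
We assign the points of $\Sigma_{ab}$ to the two indices $a$ and $b$, and the point $q$ of a
contact $(b,c,q)$ to $b$ and $c$. These {\em marked points} are all distinct.
Let $\Sigma_a$ be the set of those assigned to $a\in\cP\sqcup\cL$.
It consists of smooth points of $Y_a$.

Fix an integer $e\gg0$. For $a\in\cP\sqcup\cL$ put
$$
\Gamma_a=Y_a\cap D_{a,1}\cap\dots\cap D_{a,m},\qquad m=\dim Y_a-1,
$$
where $D_{a,j}$ is a general divisor of degree $e+nj$ passing through $\Sigma_a$.
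Thus $\Gamma_a=Y_a$ when $Y_a$ is a curve. By the Bertini theorem, $\Gamma_a$ is a smooth
irreducible curve. It contains no marked point outside $\Sigma_a$.

We choose these curves in the order of increasing $\dim Y_a$.
Then $\Gamma_a$ meets an earlier curve $\Gamma_{a'}$ only in $\Sigma_a\cap\Sigma_{a'}$,
and their tangent lines there are different.
Indeed, if $\dim Y_a\ge3$, then at least two general divisors enter the definition of $\Gamma_a$.
If $\dim Y_a=2$, then $Y_a\cap\Gamma_{a'}$ is finite by (c). Hence
$$\Gamma=\bigcup_{a\in\cP\sqcup\cL}\Gamma_a$$
is a nodal curve, and its nodes are the marked points.

Each $\Gamma_a$ is the complete intersection of $n-1$ {\em defining divisors}. They are the
$D_{a,j}$, together with $Y_a$ if $a\in\cP$, and together with the fixed divisors cutting out
$Y_a$ if $a\in\cL$. Since $e$ is large, the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{{\rm [\roman{enumi}]}}
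\item $H^1(V,\cI_{\Sigma_a}(j))=H^1(V,\cI_{\Sigma_a}\otimes K_V(j))=0$ for all $j\ge e$.
\item $H^0(\Gamma_b,\cO_{\Gamma_b}(1)(-\Sigma_{ab}))=0$ for $b\in\cL$ and $a\in\cP_b$.
\item $\Def(\Gamma_a\subset D)\to\Def(\Gamma_a)$ is smooth if $D=D_{a,j}$,
      and also if $a\in\cP$ and $D=Y_a$.
\end{enumerate}
Here [i] is Serre vanishing. Since $Y_b$ is Cohen--Macaulay, we have $H^p(Y_b,\cO(-j))=0$
for $p<\dim Y_b$ and $j\gg0$. By the Koszul resolution,
$H^0(Y_b,\cO(1))\to H^0(\Gamma_b,\cO(1))$ is then surjective, and [ii] follows from
\eqref{eq:enough points}. For [iii], note that the defining divisors have degrees
$e+n,\dots,e+nm$ and $1$, the last occurring fewer than $n$ times, and only once if $a\in\cP$.
For $e>n^2$, the degree of $D$ is not a sum of degrees of other defining divisors.
So Lemmas~\ref{lem:koszul} and~\ref{lem:flag} apply.

\subsection{Proof of Theorem~\ref{thm:arrangement}}\label{proof arrangement}

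By Proposition~\ref{prop:link}, it suffices to compare $\Def(\fA)$ with $\Def(\Gamma)$.
We use two auxiliary functors. An element of $\mathcal F(A)$ consists of a deformation of $\fA$,
of deformations $\tilde p\subset\tilde Y_b$ of the points $p\in\Sigma_{ab}$, and of
deformations $\tilde D_{a,j}$ containing $\tilde p$ for all $p\in\Sigma_a$.
An element of $\mathcal G(A)$ consists of deformations of all the curves $\Gamma_a$ and all the
marked points, such that $\tilde p\subset\tilde\Gamma_a$ for $p\in\Sigma_a$.
There are morphisms
$$
\Def(\fA)\longleftarrow\mathcal F\longrightarrow\mathcal G\longrightarrow\Def(\Gamma),
$$
given respectively by forgetting, by taking intersections and by taking the union.
The union is flat, because its two branches through $\tilde p$ are coordinate axes
for suitable formal coordinates on $V_A$.

\medskip\noindent
{\bf Step 1}\quad $\mathcal F\to\Def(\fA)$ is smooth.

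\smallskip
\Proof
The points of $\Sigma_{ab}$ lift, as they are smooth points of $Y_b$.
The divisors $D_{a,j}$ then lift by [i] and Lemma~\ref{lem:flag}.
\QED

\noindent
{\bf Step 2}\quad $\mathcal F\to\mathcal G$ is smooth.

\smallskip
\Proof
Take an element of $\mathcal F(A)$ and a lift $(\Gamma_a',p')\in\mathcal G(A')$ of its image.
By [iii] we can lift the divisors to $D'_{a,j}\supset\Gamma'_a$ and, for $a\in\cP$,
to $Y'_a\supset\Gamma'_a$.

Let $b\in\cL$ and $a\in\cP_b$. The equation of $Y'_a$ vanishes along $p'$ for every
$p\in\Sigma_{ab}$. By [ii] it vanishes on $\Gamma'_b$.
Define $Y'_b$ as the intersection of the lifts $Y'_a$ of the fixed divisors cutting out $Y_b$.
It is flat, it lifts the given deformation of $Y_b$, and it contains $\Gamma'_b$.
Repeating the argument with \eqref{eq:enough points} in place of [ii], we get
$Y'_b\subset Y'_a$ for all $a\in\cP_b$. For a contact $(b,c,q)$ we have
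$q'\subset\Gamma'_b\cap\Gamma'_c\subset Y'_b\cap Y'_c$.

We have thus obtained an element of $\mathcal F(A')$. Its image is the given one, because
$\Gamma'_a$ is contained in $Y'_a\cap\bigcap_jD'_{a,j}$ and hence is equal to it.
\QED

The last step is the heart of the proof. A smoothing of a node would give a deformation of
one branch with a pole ({\it cf}.~\cite{HH}), and we exclude this by the residue theorem.

\medskip\noindent
{\bf Step 3}\quad $\mathcal G\to\Def(\Gamma)$ is an isomorphism.

\smallskip
\Proof
A deformation of $\Gamma_a$ is determined by its restriction to $\Gamma_a\setminus\Sigma_a$,
and $\tilde p$ is the intersection of the two branches. So the morphism is injective.

We prove surjectivity by induction on the length. Let $\Gamma'$ be a deformation of $\Gamma$
over $A'$ whose restriction to $A$ comes from $(\tilde\Gamma_a,\tilde p)\in\mathcal G(A)$.
By Step~2 this element comes from $\mathcal F(A)$. Hence each $\tilde\Gamma_a$ is an intersection
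of deformations of its defining divisors. Lifting these divisors, we obtain a lift
$\Gamma_a^\circ\subset V_{A'}$ of $\tilde\Gamma_a$.
Outside $\Sigma_a$, the two lifts $\Gamma'$ and $\Gamma_a^\circ$ differ by a section
$\nu_a$ of $N_{\Gamma_a/V}\otimes J$.

Let $p\in\Sigma_a$. Choose formal coordinates $x,y,z_1,\dots,z_{n-2}$ on $V_{A'}$ at $p$
such that $\Gamma_a^\circ$ is the $x$-axis and, over $A$, the other branch is the $y$-axis.
Then $\Gamma'$ is defined by equations
$$xy=f,\qquad z_i=g_i\quad(1\le i\le n-2),$$
where $f,g_i\in J\otimes k[[x,y]]$. Consequently
\begin{equation}\label{eq:pole}
\nu_a=\frac{f(x,0)}{x}\frac{\partial}{\partial y}+\sum_i g_i(x,0)\frac{\partial}{\partial z_i}.
\end{equation}
Suppose that $f(0,0)=0$. Writing $f=xf_1+yf_2$, we turn the first equation into
$(x-f_2)(y-f_1)=0$. Then $\Gamma'$ is near $p$ the union of two smooth branches through a
common section. So it suffices to prove that $f(0,0)=0$ at each node $p$, for one of the two
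indices to which $p$ is assigned.

We claim that this index $a$ and a defining divisor $D$ of $\Gamma_a$ can be chosen so that
\begin{enumerate}
\item the other branch of $\Gamma$ is not tangent to $D$ at $p$, and
\item the sum $j$ of the degrees of the remaining defining divisors is at least $e$.
\end{enumerate}
If $p\in\Sigma_{ab}$, take the index $a\in\cP$. Some $D$ satisfies (1), because the two branches
have different tangent lines. There are $n-2\ge2$ divisors $D_{a,i}$, so at least one of them
remains and (2) holds. If $p$ is the point of a contact $(b,c,q)$, take the index $b$.
By (d), one of the divisors of degree $1$ satisfies (1), and $D_{b,1}$ remains.

The normal bundle $N_{\Gamma_a/V}$ is the direct sum of the bundles $\cO_{\Gamma_a}(D)$ attached to
the defining divisors. Let $\nu_D$ be the component of $\nu_a$ for our $D$.
By \eqref{eq:pole} it has at most simple poles, all in $\Sigma_a$.
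By (1), its principal part at $p$ is a nonzero multiple of $f(0,0)/x$.
By (2) and [i], there is a section $s$ of $K_V(j)$ which vanishes on $\Sigma_a\setminus\{p\}$
but not at $p$. By adjunction $s\nu_D$ is a rational $1$-form on $\Gamma_a$ with values in $J$.
It is regular outside $p$, so its residue at $p$ is zero. Therefore $f(0,0)=0$.
\QED

This completes the proof of Theorem~\ref{thm:arrangement}.

\section{Application to Hilbert schemes}\label{hilbert}

We now construct arrangements with prescribed deformation functors.
The assumptions on $V$ are those of \S\ref{arrangements}.

\subsection{Configurations in a linear system}\label{configurations}

A point of the projective space $|\cO(1)|$ is a divisor, and a line in it is a pencil.
By a {\em configuration} we mean finitely many labelled points and lines of $|\cO(1)|$,
with a set of prescribed incidences, such that
\begin{enumerate}
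\item the lines are mutually distinct and the graph of prescribed incidences is connected,
\item each line has prescribed incidences with at least three distinct points, and
\item the points are normal divisors, and the base loci of the lines are smooth of codimension $2$.
\end{enumerate}
Points with different labels may coincide. The base loci are connected, and they are mutually
distinct by \eqref{eq:span}. Hence the divisors and the base loci form an arrangement.

\begin{lem}\label{lem:linear}
A deformation of this arrangement over $A$ is the same as a deformation $L$ of $\cO(1)$ on $V_A$,
together with a deformation of the configuration in the projective space of the free
$A$-module $H^0(V_A,L)$.
\end{lem}
\Proof
The latter data clearly give the former. Conversely, take a deformation of the arrangement.
Let $s_i\in H^0(V_A,L_i)$, $i=1,2,3$, define the deformations of three distinct points of a line $b$.
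Then $\tilde Y_b$ is defined by $s_1=s_2=0$. Since $H^1(\cO(-1))=0$, the Koszul complex gives
$$s_3=t_1s_1+t_2s_2,\qquad t_i\in H^0(V_A,L_3\otimes L_i^{-1}).$$
On $V$, the sections $t_1$ and $t_2$ are nonzero constants. Hence they are isomorphisms,
and $s_3$ lies on the line spanned by $s_1$ and $s_2$. Any other point of $b$ differs from two
of these three, so it lies on the same line. By connectedness all the line bundles are isomorphic.
\QED

All our configurations contain a fixed line $\ell=\langle x_0,x_1\rangle$, called the {\em axis},
and its three points $x_0$, $x_0+x_1$ and $x_1$. We name them $0$, $1$ and $\infty$.
Every member of $\ell$ is smooth along the base locus, which is an ample divisor on it.
So it has isolated singularities and is normal.

In a deformation, the points $0,1,\infty$ determine $\tilde x_0$ and $\tilde x_1$ up to a common unit.
A labelled point $x_0+ux_1$ incident to the axis is called a {\em variable} with value $u\in k$.
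It deforms to $\tilde x_0+\tilde u\tilde x_1$ with a well-defined $\tilde u\in A$.
The points $0$ and $1$ are variables with constant coordinates.
Adding a new variable multiplies the deformation functor by a formal affine line.

\subsection{Imposing an equation}\label{equation}

The following is a form of von Staudt's calculus. As in \cite{LV}, general auxiliary parameters
are used to avoid degenerate positions. Let $\fA$ be an arrangement which contains a configuration as above.

\begin{lem}\label{lem:staudt}
Let $u_1,\dots,u_m$ be variables and $f$ a polynomial with integer coefficients such that
$f(u_1,\dots,u_m)=0$. By adding points and lines, we can enlarge $\fA$ to an arrangement $\fA'$
such that $\Def(\fA')\to\Def(\fA)$ is a smooth morphism onto the subfunctor defined by
$f(\tilde u_1,\dots,\tilde u_m)=0$.
\end{lem}
\Proof
When the conclusion holds, we say that the equation can be {\em imposed}.
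Let $a_i,a_i'$ $(i=1,2,3)$ be vectors representing labelled points of the axis, and assume that
points with different subscripts are distinct. Let $[\ ,\ ]$ be the determinant on
$\langle x_0,x_1\rangle$. We first show that
\begin{equation}\label{eq:quadrangle}
[a_1,a_3'][a_2,a_1'][a_3,a_2']=[a_2,a_3'][a_3,a_1'][a_1,a_2']
\end{equation}
can be imposed whenever it holds over $k$.

Consider a complete quadrangle with vertices $h_0,\dots,h_3$ outside the axis, whose sides
$\langle h_0,h_i\rangle$ and $\langle h_i,h_j\rangle$ pass through $a_i$ and $a'_l$ respectively,
where $\{i,j,l\}=\{1,2,3\}$. Over any $A$, the first three incidences mean that, after rescaling,
$h_i=h_0+\lambda_ia_i$ with units $\lambda_i$. The other three mean that
$$\lambda_i[a_i,a'_l]=\lambda_j[a_j,a'_l].$$
All these brackets are units. So the $\lambda_i$ exist if and only if \eqref{eq:quadrangle} holds,
and then $h_0$ and $\lambda_1$ are free parameters. Hence adding the four vertices and the six
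sides imposes \eqref{eq:quadrangle}.

Take $h_0$ general in $H^0(\cO(1))$. Then each $h_i$ is general. By the Bertini theorem the vertices
and the base loci of the sides are smooth, and the latter contain none of the earlier $Y_b$.
No three vertices are collinear, so the six sides are distinct. Thus we get an arrangement again.

For variables $u,u',v,v'$, take $(a_1,a_1')=(u,u')$ and $(a_2,a_2')=(v,v')$.
With $(a_3,a_3')=(\infty,\infty)$ and $(\infty,0)$, the equation \eqref{eq:quadrangle} becomes
$$
u+u'=v+v'\qquad\mbox{and}\qquad uu'=vv',
$$
respectively. So these can be imposed if the sets of values $\{u,u'\}$ and $\{v,v'\}$ are disjoint
and, in the second case, do not contain $0$.

The disjointness is unnecessary. Indeed, add a variable $t$ with a general value and a variable $t'$
with value $u+u'-t$, and impose both $u+u'=t+t'$ and $v+v'=t+t'$. The product is treated in the same way.

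Therefore, at the cost of a smooth morphism, we can adjoin a variable which in every deformation equals
the sum or the difference of two given variables. We can also adjoin their product if their values
are nonzero. In general, write each factor as a sum of two new variables with nonzero values and expand.
By repetition we adjoin a variable $w$ equal to $f(u_1,\dots,u_m)$. Finally we impose $w+0=0+0$.
\QED

\paragraph{Proof of Theorem~\ref{thm:murphy}}
We may assume that $Z\subset\mathbb A^m$ is defined by polynomials $f_1,\dots,f_r$ with integer coefficients.
Start with a general axis, its points $0,1,\infty$, and $m$ variables whose values are the coordinates of $z$.
Since $\Pic V$ is smooth, Lemma~\ref{lem:linear} shows that the deformation functor is smooth over
the completion of $\mathbb A^m$ at $z$. Impose $f_1=\dots=f_r=0$ by Lemma~\ref{lem:staudt}.
The deformation functor of the resulting arrangement is smooth over the completion of $Z_k$ at $z$.
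Now apply Theorem~\ref{thm:arrangement}.
\QED

\subsection{Reading the moduli of $V$}\label{moduli}

From now on $\car k=0$. To use elements of $k_V$ as coefficients, we construct an arrangement
whose variables are coordinates of points of $V$.

Let $x_0,\dots,x_{n+1}$ be general sections of $\cO(1)$. They define a finite birational morphism
$\varphi:V\to\bar V$ onto a hypersurface $\bar V\subset\mathbb P^{n+1}$, and $\varphi$ is an immersion
outside a subset of codimension $\ge2$. Let $q_1,\dots,q_m$ be general points of $V$, with $m\gg0$. Put
$$
\rho_{ij}=(x_i/x_{i-1})(q_j),\qquad h_{ij}=x_i-\rho_{ij}x_{i-1}\qquad(1\le i\le n+1).
$$

Take the points $x_i$, $x_0+x_1$, $x_{i-2}+x_i$ and $h_{ij}$, and the lines
$\ell_i=\langle x_{i-1},x_i\rangle$ and $\langle x_{i-2},x_i\rangle$, with the evident incidences.
The axis is $\ell_1$. The projection from $x_{i-2}+x_i$ maps $\ell_i$ to $\ell_{i-1}$ by
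$$x_{i-1}+ux_i\longmapsto x_{i-2}-u^{-1}x_{i-1}.$$
We carry each $h_{ij}$ to the axis by these projections, adding all the image points and projecting lines.
This produces a variable $u_{ij}$, whose value is $\rho_{ij}$ for even $i$ and $-1/\rho_{ij}$ for odd $i$.
The lines are mutually distinct, and each point or line, taken by itself, is general in $|\cO(1)|$.
Hence we have a configuration.

For each $j$ we add to its arrangement the subvarieties
$$
Y_{b_j}:\ h_{2j}=h_{n+1,j}=0,\qquad Y_{c_j}:\ h_{1j}=h_{3j}=h_{4j}=\dots=h_{nj}=0,
$$
where $\cP_{b_j}$ and $\cP_{c_j}$ consist of the displayed divisors, and the contact $(b_j,c_j,q_j)$.
Let us check that the result $\fA_0$ is an arrangement.
For a fixed $j$, the $h_{ij}$ are general sections vanishing at $q_j$. So $Y_{b_j}$ and the curve $Y_{c_j}$
are smooth, and (d) holds. The curves $Y_{c_j}$ are disjoint, since $x_0,\dots,x_n$ have no common zero.
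Each line of the configuration contains some $x_i$ or $x_{i-2}+x_i$, so its base locus misses $q_j$.
So does $Y_{b_{j'}}$ for $j'\ne j$. This gives (c).

By Lemma~\ref{lem:linear}, a deformation of $\fA_0$ gives a line bundle and sections
$\tilde x_0,\dots,\tilde x_{n+1}$. They are normalized up to a common unit by the points $x_0+x_1$ and
$x_{i-2}+x_i$. The contacts say precisely that
\begin{equation}\label{eq:contact}
\tilde\rho_{ij}=(\tilde x_i/\tilde x_{i-1})(\tilde q_j).
\end{equation}
Let $G$ be the smooth irreducible variety parametrizing line bundles $L$ in a connected open neighborhood
of $\cO(1)$ in $\Pic V$, systems $(x_0:\dots:x_{n+1})$ of sections of $L$, and points $q_1,\dots,q_m$ as above.
We have shown that $\Def(\fA_0)$ is the completion of $G$ at the given point, and that the $\tilde u_{ij}$
are induced by functions $u_{ij}$ on $G$. Very ampleness and \eqref{eq:vanishing} are open conditions on $L$.
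So we are free to take the given point general in $G$.

\begin{lem}\label{lem:algebraic}
Every element of $k_V$ is algebraic over the subfield $K=\mathbb Q(u_{ij})$ of $k(G)$.
\end{lem}
\Proof
Let $\Omega$ be an algebraic closure of $k(G)$, and consider the generic member of $G$.
Since $m\gg0$, the hypersurface $\bar V$ is the only one of its degree through the points
$\varphi(q_j)$. These points have coordinates in $K$. Hence $\bar V$ is defined over $K$, and its
normalization $V_\Omega$ is defined over the algebraic closure $\bar K$.

The smallest algebraically closed field of definition $k'$ of $V_\Omega$ is therefore contained in
$\bar K\cap k_V$. A model over $k'$ becomes isomorphic to $V$ over $\Omega$, and hence already over the
algebraically closed field $k$. Thus $k_V=k'\subset\bar K$.
\QED

\paragraph{Proof of Theorem~\ref{thm:classification}}
The condition is necessary because the Hilbert scheme commutes with extension of the base field.

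Conversely, let $Z$ be defined by equations $f_l(y,t_1,\dots,t_s)=0$ in the coordinates $y$,
where the $f_l$ have integer coefficients and $t_\alpha\in k_V$.
By Lemma~\ref{lem:algebraic} there are polynomials $P_\alpha(U,T)$ with integer coefficients such that
$$
P_\alpha(u,t_\alpha)=0\quad\mbox{and}\quad\frac{\partial P_\alpha}{\partial T}(u,t_\alpha)\ne0
\qquad\mbox{in $k(G)$},
$$
where $u=(u_{ij})$. Construct $\fA_0$ from a general point of $G$, at which these derivatives do not vanish.
Add variables $T_\alpha$ with values $t_\alpha$, and impose $P_\alpha(u,T_\alpha)=0$.
A simple root lifts uniquely, so these equations are equivalent to $\tilde T_\alpha=t_\alpha$.

Next add variables $y$ whose values are the coordinates of $z$, and impose $f_l(y,T_1,\dots,T_s)=0$.
The deformation functor of the resulting arrangement is smooth over the completion of $G\times Z_k$.
Theorem~\ref{thm:arrangement} gives the required curve.
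\QED

\subsection{Examples and remarks}\label{examples}

Example~\ref{ex:higher} is Theorem~\ref{thm:murphy} for $Z=\Spec\mathbb Z[t]/(t^r)$.
In the same way, every Artin local algebra over $k_V$ gives the generic structure of infinitely many
components of $\Hilb^{sc}V$.

The sufficiency in Example~\ref{ex:four lines} follows from Theorem~\ref{thm:classification}.
Conversely, suppose that the singularity occurs at $[C]$. Then it occurs at all points of an open
neighborhood of $[C]$ in the singular locus of $\Hilb^{sc}V$, and hence at a point defined over $k_V$.
The tangent cone there consists of four hyperplanes of a pencil. Their cross-ratio $\lambda$ must lie in $k_V$.

\begin{rmk}\label{rmk:sharp}
Let $V$ be a complex Calabi--Yau $3$-fold. The complete local ring of $\Hilb^{sc}V$ at any point is
the quotient of a power series ring by the partial derivatives of a single series $\Phi$
(\cite[Theorem~6.1]{Clemens}; see also \cite{BBJ}).
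It follows that the node $xy=0$ does not occur. Indeed, we may split off the quadratic part of $\Phi$
and assume that $\Phi$ has order $\ge3$. The partial derivatives of its cubic term would then span the
line generated by a quadric of rank $2$. But a cubic form with proportional partial derivatives is a cube.
\end{rmk}

\section{Application to Hom schemes}\label{hom}

In this section $k=\mathbb C$. To prove Theorem~\ref{thm:hom}, we first construct a variety $W$ whose
Hom schemes have the given singularity. Then we blow up a curve which prevents $W$ from deforming.

Let $Z\subset\mathbb A^m$ be defined by polynomials $g_1,\dots,g_r$ with integer coefficients.
Repeating equations if necessary, we may assume that $m+r\ge3$.
As is customary for neighborhoods of rational curves ({\it cf}.~\cite{Katz}), we glue two affine spaces
with coordinates $(x,y,w)$ and $(x',y',w')$ by
$$
x'=x^{-1},\qquad y'=y\in\mathbb A^m,\qquad w_i'=x^2w_i+xg_i(y)\quad(1\le i\le r).
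$$
The result $W^\circ$ is a torsor over $\mathbb P^1\times\mathbb A^m$ under $\cO(-2)^{\oplus r}$.
Its class is $(g_1\eta,\dots,g_r\eta)$, where $\eta$ generates $H^1(\mathbb P^1,\cO(-2))$.
Let $W$ be a smooth projective compactification of $W^\circ$ defined over $\mathbb Q$.
It is rational of dimension $\ge4$, and it contains the curve $R=\{y=z,\ w=0\}\simeq\mathbb P^1$.

\begin{lem}\label{lem:hom}
Let $X$ be a smooth projective curve of genus $g$, and $f:X\to R$ a morphism of degree $>g$.
Then $(\Hom(X,W),[f])\sim(Z_{\mathbb C},z)$.
\end{lem}
\Proof
A deformation of $f$ over $A$ consists of a deformation $\tilde f:X_A\to\mathbb P^1$, of a point
$\tilde y\in A^m$ lifting $z$, and of a section of the pulled-back torsor.
Since $H^0(f^*\cO(-2))=0$, such a section is unique if it exists, and $H^1(X_A,\tilde f^*\cO(-2))$ is a
free $A$-module. The trace map shows that $f^*\eta\ne0$, so $\tilde f^*\eta$ is part of a basis.
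Hence the section exists if and only if $g_i(\tilde y)=0$ for all $i$.
Thus $\Hom(X,W)$ is formally isomorphic at $[f]$ to $\Hom(X,\mathbb P^1)\times Z_{\mathbb C}$.
The first factor is smooth, because $H^1(f^*\cO(2))=0$.
\QED

\begin{lem}\label{lem:freeze}
There is a smooth connected curve $C\subset W$, disjoint from $R$, such that
\begin{enumerate}
\item $\Hilb^{sc}W$ is nonsingular at $[C]$, and
\item every first order deformation $\tilde W$ of $W$ to which $C$ extends is trivial.
\end{enumerate}
\end{lem}
\Proof
Apply \S\ref{moduli} to $W$, using a general $\bar{\mathbb Q}$-point of $G$.
The sheaf $N_\varphi=\coker(T_W\to\varphi^*T_{\mathbb P^{n+1}})$ has projective dimension $\le1$ and is
locally free in codimension one. So it is torsion free, and for $m\gg0$ no nonzero section of it
vanishes at all the $q_j$. The values $u_{ij}$ are algebraic numbers, and we impose their minimal polynomials.
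Let $\fA$ be the resulting arrangement, and $\Gamma$ and $C$ the curves constructed from it in
\S\ref{arrangements}. General choices give $R\not\subset\Gamma$, so we can take $C$ disjoint from $R$.

The functor $\Def(\fA)$ is smooth over a fiber of the morphism $(u_{ij}):G\to\mathbb A^{(n+1)m}$.
This fiber is nonsingular at our point by generic smoothness. Hence we have (1).

Suppose that $C$ extends to $\tilde W$. Since $H^2(\cO_W)=0$, every line bundle on $W$ lifts to $\tilde W$.
Apart from flatness, this is the only property of $V_{A'}$ used in the lifting arguments of
\S\ref{arrangements} and \S\ref{hilbert}. They therefore apply to the extension $k[t]/(t^2)\to k$, with
$\tilde W$ in place of $V_{A'}$. By the proof of Proposition~\ref{prop:link}, the curve $\Gamma$ extends
to $\tilde W$. By Steps~3 and~2 of \S\ref{proof arrangement}, so does $\fA$.

We obtain $\tilde\varphi:\tilde W\to\mathbb P^{n+1}$ and points $\tilde q_j$ satisfying \eqref{eq:contact}.
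The imposed equations make the $\tilde\rho_{ij}$ constant, so the points $\tilde\varphi(\tilde q_j)$ are constant.
First order deformations of the pair $(W,\varphi)$ are classified by $H^0(N_\varphi)$ (\cite{Horikawa}).
The class of $(\tilde W,\tilde\varphi)$ vanishes at every $q_j$, and hence is zero. This proves (2).
\QED

\paragraph{Proof of Theorem~\ref{thm:hom}}
Let $\pi:V\to W$ be the blow-up along $C$. We have $R\pi_*T_V=\ker(T_W\to N_{C/W})$.
So $H^1(T_V)$ is the space of first order deformations of the pair $(W,C)$.
Consider the family of blow-ups of $W$ along the curves $C'$ near $C$.
By Lemma~\ref{lem:freeze}, its base is nonsingular and its Kodaira--Spencer map is surjective.
Hence the Kuranishi space of $V$ is nonsingular. By the completeness theorem \cite{KS}, every
sufficiently small deformation $V'$ of $V$ is the blow-up of $W$ along a curve $C'$ disjoint from $R$.
Then $V'\to W$ is an isomorphism over a neighborhood of $R$, and Lemma~\ref{lem:hom} gives the theorem.
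\QED

The curves constructed in this paper move in families of large dimension, because of the many general
divisors involved. We do not know whether these parameters can be removed.

\begin{prob}
Let $V$ be a smooth complex projective variety of dimension $\ge4$ with $H^0(T_V)=0$.
Is every germ of a scheme of finite type over $k_V$ isomorphic, in the \'etale topology,
to a germ of $\Hilb^{sc}V$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{Artin} M.~Artin, Algebraic approximation of structures over complete local rings,
Publ. Math. IH\'ES {\bf 36} (1969), 23--58.

\bibitem{BBJ} C.~Brav, V.~Bussi and D.~Joyce, A Darboux theorem for derived schemes with shifted
symplectic structure, J. Amer. Math. Soc. {\bf 32} (2019), 399--443.

\bibitem{Buium} A.~Buium, Fields of definition of algebraic varieties in characteristic zero,
Compositio Math. {\bf 61} (1987), 339--352.

\bibitem{CIK} Y.~Choi, H.~Iliev and S.~Kim, Components of the Hilbert scheme of smooth projective
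curves using ruled surfaces II: existence of non-reduced components, arXiv:2208.12470.

\bibitem{CLM} C.~Ciliberto, A.~Lopez and R.~Miranda, Remarks on the obstructedness of cones over
curves of low genus, arXiv:alg-geom/9501002.

\bibitem{Clemens} H.~Clemens, Cohomology and obstructions II: Curves on K-trivial threefolds,
arXiv:math/0206219.

\bibitem{FP} B.~Fantechi and R.~Pardini, On the Hilbert scheme of curves in higher-dimensional
projective space, Manuscripta Math. {\bf 90} (1996), 1--15.

\bibitem{Gillet} H.~Gillet, Differential algebra: a scheme theory approach, in
{\it Differential algebra and related topics}, World Scientific, 2002, 95--123.

\bibitem{HH} R.~Hartshorne and A.~Hirschowitz, Smoothing algebraic space curves,
Lecture Notes in Math. {\bf 1124}, Springer, 1985, 98--131.

\bibitem{Horikawa} E.~Horikawa, On deformations of holomorphic maps I,
J. Math. Soc. Japan {\bf 25} (1973), 372--396.

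\bibitem{Katz} S.~Katz, Versal deformations and superpotentials for rational curves in smooth
threefolds, arXiv:math/0010289.

\bibitem{Kleppe} J.~O.~Kleppe, Liaison of families of subschemes in $\mathbb P^n$,
Lecture Notes in Math. {\bf 1389}, Springer, 1989, 128--173.

\bibitem{KS} K.~Kodaira and D.~C.~Spencer, A theorem of completeness for complex analytic fibre
spaces, Acta Math. {\bf 100} (1958), 281--294.

\bibitem{LV} S.~H.~Lee and R.~Vakil, Mn\"ev--Sturmfels universality for schemes,
Clay Math. Proc. {\bf 18}, Amer. Math. Soc., 2013, 457--468.

\bibitem{Mnev} N.~E.~Mn\"ev, The universality theorems on the classification problem of configuration
varieties and convex polytopes varieties, Lecture Notes in Math. {\bf 1346}, Springer, 1988, 527--543.

\bibitem{MN} S.~Mukai and H.~Nasu, Obstructions to deforming curves on a 3-fold, I: A generalization
of Mumford's example and an application to Hom schemes, J. Algebraic Geom. {\bf 18} (2009), 691--709.

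\bibitem{Mumford} D.~Mumford, Further pathologies in algebraic geometry,
Amer. J. Math. {\bf 84} (1962), 642--648.

\bibitem{Nasu} H.~Nasu, Obstructions to deforming space curves lying on a complete intersection of
quadrics, arXiv:2610.30962.

\bibitem{PS} C.~Peskine and L.~Szpiro, Liaison des vari\'et\'es alg\'ebriques I,
Invent. Math. {\bf 26} (1974), 271--302.

\bibitem{V} R.~Vakil, Murphy's law in algebraic geometry: Badly-behaved deformation spaces,
Invent. Math. {\bf 164} (2006), 569--590.

\end{thebibliography}

\end{document}
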